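# Distortion and Zimmer's conjecture for area-preserving homeomorphisms of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every action of a non-uniform irreducible higher-rank lattice on a compact surface by area-preserving homeomorphisms has finite image. This includes all finite-index subgroups of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$. No differentiability is assumed. The main step is that the group of area-preserving homeomorphisms of a closed orientable surface that are isotopic to the identity has no distortion elements, except possibly irrational pseudo-rotations of the sphere.

## 1. Introduction

One motivation for studying big mapping class groups and their hyperbolic graphs is to find obstructions to group actions by *homeomorphisms* on surfaces of finite type [Ca; Ra, §6]. The central test case is Zimmer's conjecture that higher-rank lattices have no infinite area-preserving actions on surfaces.

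An element $f$ of a group is a *distortion element* if it has infinite order and, in some finitely generated subgroup, the word length of $f^n$ is $o(n)$.

### Previous results

For diffeomorphisms, Polterovich [Po] and Franks–Handel [FH03, FH06] treated non-uniform lattices; the results of [Po, FH06] rest on excluding distortion elements. Brown–Fisher–Hurtado [BFH] and Brown–Damjanović–Zhang [BDZ] covered uniform lattices too, in class $C^1$. Lee–Miller [LM] recently treated all Kazhdan groups in class $C^9$. All these proofs use derivatives.

For homeomorphisms, the one-dimensional problem was solved by Witte [Wi] and Deroin–Hurtado [DH]. In dimension two there are results for $\mathrm{SL}_n(\mathbb Z)$ itself that rely on its torsion, for example [BV]. They do not apply to torsion-free subgroups of finite index. There are also sufficient conditions for a homeomorphism to be undistorted, through displacement in the universal cover [Mi] or quasimorphisms [JW, BKMS]. In the other direction, every infinite-order homeomorphism of $S^2$ is a distortion element of $\mathrm{Homeo}(S^2)$ [CF]. To my knowledge, the area-preserving $C^0$ problem was open for finite-index subgroups of $\mathrm{SL}_n(\mathbb Z)$, for every $n\ge 3$ and every surface.

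### New results

Throughout, $\mu$ is a Borel probability measure with no atoms and full support, such as normalized area. We write $\mathrm{Homeo}_0(\Sigma,\mu)$ for the group of $\mu$-preserving homeomorphisms of $\Sigma$ that are isotopic to the identity.

**Theorem A.** *Let $\Sigma$ be a closed connected orientable surface, and let $f$ be a distortion element of $\mathrm{Homeo}_0(\Sigma,\mu)$. Then $\Sigma=S^2$, and $f$ has exactly two periodic points, both fixed.*

**Theorem B.** *Let $\Gamma$ be a non-uniform irreducible lattice in a connected semisimple Lie group with finite center, no compact factors, and real rank at least two. Every action of $\Gamma$ by $\mu$-preserving homeomorphisms on a compact connected surface has finite image. The surface may be non-orientable or have boundary.*

**Corollary C.**

1. *The group of area-preserving homeomorphisms of the disc that fix the boundary pointwise has no distortion elements. Its finitely generated nilpotent subgroups are virtually abelian. The same holds for $\mathrm{Homeo}_0(\Sigma,\mu)$ when $\Sigma$ is closed, orientable and of positive genus.*
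2. *Every $\mu$-preserving action of Higman's group by homeomorphisms on a compact connected surface is trivial.*

Higman's group acts faithfully on the line [RT], and hence on every surface, so the measure is essential in (2). We do not treat uniform lattices or actions without an invariant measure. Nor do we decide whether the exception in Theorem A occurs.

### Method

We let homeomorphisms act on *nets*, which are finite graphs whose complementary regions have small area. We build analogues of subsurface projections [MM] on nets, from twisting annuli (§3) and from horseshoes (§4). Area forces every net to cross these objects, as every loop crosses a witness in [Ra]. We then show that a potential distortion element has one of the two (§§5–6).

Using actual curves instead of isotopy classes follows [BHW], and area constraints on curves appear in [JW]. Lemma 4.1 and the configuration that we call a horseshoe come from the forcing theory of Le Calvez–Tal [LT18, LT22]. Section 5 adapts ideas from the structure theorems of [FH12, LT18] and the study of bands in [GLP]. We prove the versions that we need.

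## 2. Results used

Let $g$ be a homeomorphism of the open annulus $\mathbb R/\mathbb Z\times\mathbb R$ that preserves orientation and each end. Let $\tilde g$ be a lift, and let $\tau$ be the deck translation. Write $d(\tilde g,x)$ for the horizontal displacement under $\tilde g$ of any lift of $x$. A positively recurrent point $x$ has *rotation number* $\rho\in\mathbb R$ if $d(\tilde g^n,x)/n\to\rho$ along every sequence $n\to+\infty$ for which $g^n(x)$ stays in a compact set.

**(PB) Poincaré–Birkhoff theorem** [LC05; GLP, §2.2]. *Suppose every essential simple loop meets its image under $g$. If two positively recurrent points have rotation numbers $\rho_1<\rho_2$, then every reduced fraction $m/q\in(\rho_1,\rho_2)$ is the rotation number of a point of period $q$.*

The intersection hypothesis holds whenever $g$ preserves a locally finite measure of full support that is finite near one end.

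A path is *transverse* to an oriented foliation if it locally crosses the leaves from right to left.

**(F) Transverse foliations** [BCL, LC05]. *Let $I_0$ be an isotopy from the identity to a homeomorphism $f$ of an oriented surface $S$. Suppose it fixes a finite, possibly empty, set $Z_0$ pointwise. Then there are a closed set $Z\supset Z_0$, an isotopy $I$ from the identity to $f$ fixing $Z$ pointwise, and an oriented topological foliation of $S\setminus Z$, such that:*

- *each trajectory of $I$ is homotopic in $S$, rel endpoints, to the corresponding trajectory of $I_0$;*
- *each trajectory of $I$ in $S\setminus Z$ is homotopic in $S\setminus Z$, rel endpoints, to a transverse path.*

**(P) Periodic points** [LC06]. *Let $\Sigma$ be closed and orientable, and let $\mathrm{id}\neq f\in\mathrm{Homeo}_0(\Sigma,\mu)$. Suppose either that $\Sigma=S^2$ and $f$ has at least three fixed points, or that the genus is positive and $\mu$ has rotation vector zero for some isotopy from the identity to $f$. Then $f$ has periodic points of arbitrarily large period.*

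**(E) Prime ends** [Mat]. *Let $U$ be an open annulus in a closed orientable surface, neither of whose ends is a puncture. Adding the prime ends compactifies $U$ to a closed annulus. Every homeomorphism of the surface that preserves $U$ extends to this compactification. A half-open arc in $U$ that converges to a point of $\partial U$ converges in the compactification.*

**(R) Maps without periodic points** [LT22, Theorem A and Proposition F]. *If the annulus homeomorphism $g$ has no periodic point, then every positively recurrent point has a rotation number, and this number is irrational.*

Indeed, such a map has no topological horseshoe in the sense of [LT22]. Their Theorem A gives existence, and their Proposition F, applied to $\tau^{-m}\tilde g^q$, excludes the value $m/q$.

Until §7, $\Sigma$ is closed, connected and oriented, and $f\in\mathrm{Homeo}_0(\Sigma,\mu)$. Note that nonzero powers of distortion elements are distortion elements.

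## 3. Nets and twisting annuli

A *graph* is a subset of $\Sigma$ homeomorphic to a finite 1-complex. For $a>0$, an *$a$-net* is a connected graph all of whose complementary components have measure less than $a$.

Homeomorphisms that preserve $\mu$ permute the $a$-nets. An $a$-net meets every connected open set of measure at least $a$.

**Lemma 3.1.** *Given graphs $K,K'$ and $a>0$, there is an $a$-net that meets $K\cup K'$ in a finite set.*

*Proof.* Let $E$ consist of the vertices of $K$ and $K'$, together with the points of $K\cap K'$ near which the two graphs do not coincide. This set is compact. If an arc lies in $K\cap K'$, the graphs coincide near each of its interior points that is not a vertex. So $E$ contains no arc. As $E$ lies in the union of $K$ and a finite set, it is totally disconnected.

It follows that $\Sigma\setminus E$ is connected, and that every point of $\Sigma$ is interior to arbitrarily small closed discs whose boundaries miss $E$. The set $(K\cup K')\setminus E$ is a closed one-dimensional submanifold of $\Sigma\setminus E$. Triangulate $\Sigma\setminus E$ so that it is a subcomplex.

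Cover $\Sigma$ by the interiors of finitely many discs of measure less than $a$, whose boundaries are polygonal curves in $\Sigma\setminus E$ in general position with this subcomplex. Join these curves by finitely many polygonal arcs, also in general position. The result is a connected graph, and each complementary component lies in one of the discs. ∎

**Lemma 3.2.** *Suppose that, for some $a>0$, there is a real function $h$ on the set of $a$-nets such that:*

1. *for each $m$ there is $C(m)$ with $|h(N)-h(N')|\le C(m)$ whenever $N\cup N'$ is a graph with at most $m$ vertices;*
2. *for some $a$-net $N$, the ratio $h(f^nN)/n$ has a nonzero limit.*

*Then $f$ is not a distortion element.*

*Proof.* Let $S$ be a finite symmetric generating set of a subgroup $G\le \mathrm{Homeo}_0(\Sigma,\mu)$ containing $f$. For each $s\in S$, choose an $a$-net $N_s$ that meets $N\cup sN$ in a finite set. Choose $m$ bounding the number of vertices of all the graphs $N\cup N_s$ and $sN\cup N_s$. Their images under any $g\in G$ obey the same bound, so
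$$|h(gN)-h(gsN)|\le 2C(m).$$
Thus $|h(f^nN)-h(N)|\le 2C(m)\,|f^n|_S$, and $|f^n|_S$ grows linearly. ∎

**Proposition 3.3.** *Suppose $f$ preserves an open annulus $U\subset\Sigma$ and each of its ends. Suppose a core curve of $U$ separates $\Sigma$, and $\Sigma\setminus U$ has interior points on both sides of it. If a lift of $f|_U$ has different rotation numbers on the two circles of prime ends, then $f$ is not a distortion element.*

*Proof.* Neither end is a puncture, because the complement has interior on both sides. Identify the prime-end compactification with $\mathbb R/\mathbb Z\times[0,1]$.

Choose an open disc in $\Sigma\setminus U$ on each side, and let $a$ be the smaller of their measures. Every $a$-net contains an arc joining these discs. It therefore contains a *crosscut*: an open arc in $U$ joining the two ends, with endpoints in $\partial U$. By (E), a crosscut $\alpha$ extends to an arc joining the two boundary circles. Lift this arc to $\mathbb R\times[0,1]$, and let $w(\alpha)$ be the horizontal coordinate of its top endpoint minus that of its bottom endpoint.

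Let $\alpha\ne\alpha'$ be crosscuts in a graph with at most $m$ vertices. Every component of $\alpha\cap\alpha'$ contains a vertex, because the arcs can part only at a vertex. So a fixed lift of $\alpha$ meets at most $m$ lifts of $\alpha'$. On the other hand, it meets every lift of $\alpha'$ whose endpoints are strictly linked with its own. These lifts are indexed by the integers in an open interval of length $|w(\alpha)-w(\alpha')|$. Hence
$$|w(\alpha)-w(\alpha')|\le m+2.$$

Choose a crosscut $\alpha_N$ in each $a$-net $N$, and put $h(N)=w(\alpha_N)$. The inequality gives condition (1) of Lemma 3.2. It also shows that $h(f^nN)-w(f^n\alpha_N)$ is bounded in $n$. Finally, $w(f^n\alpha_N)/n$ converges to the difference of the two boundary rotation numbers, which gives condition (2). ∎

## 4. Horseshoes

A *Brouwer model* for $f$ consists of:

- a connected $f$-invariant open set $M\subsetneq\Sigma$, with universal cover $\pi:X\to M$;
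- a lift $F:X\to X$ of $f|_M$ that commutes with the deck group;
- an oriented foliation of $M$ such that, for its lift to $X$, every $x\in X$ is joined to $Fx$ by a transverse path.

When (F) is applied to an invariant open subset $S\subset\Sigma$, each component of $S\setminus Z$ other than $\Sigma$ itself gives a Brouwer model.

The space $X$ is a plane. Each leaf $\phi\subset X$ is a properly embedded line, with an open left side $L(\phi)$ and an open right side $R(\phi)$. A transverse path in $X$ meets each leaf at most once. In particular, $F$ has no periodic points.

Call $\overline{R(\phi)}$ a *source* and $\overline{L(\phi)}$ a *sink*, and call both *half-planes*. A source $A$ and a sink $B$ satisfy
$$F^{-1}A\subset\operatorname{int}A,\qquad FB\subset\operatorname{int}B.$$
Write $A\to B$ if $F^nA\cap B\ne\emptyset$ for some $n\geq 0$, and hence for all large $n$.

A family of pairwise disjoint half-planes is locally finite, since a flow box meets at most two of them. Finitely many disjoint half-planes have a cyclic order at infinity. If $H_1,H_2,H_3,H_4$ occur in this order, we call the pairs $\{H_1,H_3\}$ and $\{H_2,H_4\}$ *linked*. In that case, every path-connected set containing $H_1\cup H_3$ meets every path-connected set containing $H_2\cup H_4$.

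**Lemma 4.1** (after [LT18]). *Let sources $A,A'$ and sinks $B,B'$ be pairwise disjoint, with $\{A,B\}$ and $\{A',B'\}$ linked. If $A\to B$ and $A'\to B'$, then $A\to B'$.*

*Proof.* For large $n$, the sets $F^nA\cup B$ and $A'\cup F^{-n}B'$ are path-connected and contain the respective pairs. So they meet. We have $F^nA\cap A'=\emptyset$ because $A'\subset F^nA'$. Likewise $B\cap F^{-n}B'=\emptyset$, and $B\cap A'=\emptyset$ by hypothesis. Hence $F^nA$ meets $F^{-n}B'$. ∎

A *horseshoe* consists of a deck transformation $T$, a source $A_0$ and a sink $B_0$ with these properties:

- the half-planes $A_i=T^iA_0$ and $B_i=T^iB_0$, $i\in\mathbb Z$, are pairwise disjoint;
- they are cyclically ordered as $\dots,A_0,B_0,A_1,B_1,\dots$;
- $A_0\to B_j$ for all large $j$.

The definition is symmetric under inverting $F$ and $T$ and exchanging sources with sinks.

**Proposition 4.2.** *If a Brouwer model for $f$ has a horseshoe, then $f$ is not a distortion element.*

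*Proof.* Call a compact embedded arc in $M$ *horizontal* if some lift misses every $A_i$ and meets at least two of the $B_j$. Call it *vertical* if some lift misses every $B_j$ and meets at least two of the $A_i$. The map $f$ preserves horizontal arcs, and $f^{-1}$ preserves vertical arcs.

**Step 1. Every horizontal arc meets every vertical arc.**

Take lifts $H$ and $V$ as in the definitions. Say $H$ meets $B_i$ and $B_j$, with $i<j$. After translating by a power of $T$, the arc $V$ meets $A_j$ and $A_l$ for some $l>j$. The pairs $\{B_i,B_j\}$ and $\{A_j,A_l\}$ are linked. Thus $H\cup B_i\cup B_j$ meets $V\cup A_j\cup A_l$, and this forces $H\cap V\neq\emptyset$.

**Step 2. Horizontal arcs have diameter bounded below. For each $m$ there is $r$ such that the image under $f^r$ of any horizontal arc contains $m$ disjoint horizontal arcs.** By symmetry, the same statements hold for vertical arcs and $f^{-r}$.

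For each large $q>0$, choose $k_q$ and a compact path
$$V_q\subset F^{-k_q}(\operatorname{int}B_q)$$
joining $A_0$ to $A_1$. These paths are pairwise disjoint, and they miss $B_i$ for $i\le0$.

Every horizontal arc has a lift $H$ that misses all the $A_l$ and meets both $B_0$ and some $B_i$ with $i<0$. The pairs $\{B_i,B_0\}$ and $\{A_0,A_1\}$ are linked, so
$$H\text{ meets every }V_q.\tag{4.1}$$
In particular, $H$ joins two fixed disjoint compact subsets of $X$. This bounds the diameter of its projection from below.

For $r$ large in terms of $m$ alone, (4.1) shows that $F^rH$ meets $2m$ different sinks $B_q$. Mark one point in each, and pair off consecutive marked points along the arc. This gives $m$ disjoint subarcs. Their projections are horizontal, and they are disjoint because the original arc is embedded.

**Step 3. There are $a>0$ and $k\geq 1$ such that, for every $a$-net $N$, either $f^kN$ contains a horizontal arc or $f^{-k}N$ contains a vertical arc.**

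Choose three distinct, very negative indices $i_1,i_2,i_3$, and then a large $k$. Each half-plane $F^kA_{i_s}$ meets $B_{-1}$ and $B_0$. It contains neither, since $B_j\subset F^{-k}B_j$ and $B_j$ is disjoint from $A_{i_s}$. So its boundary line contains an arc $H_s$ from $B_{-1}$ to $B_0$ whose interior misses both.

The arcs $H_1,H_2,H_3$ are disjoint and miss every $A_i$. Number them so that $H_2$ lies between the other two. Let $Q$ be the compact rectangle bounded by $H_1$, $H_3$ and arcs of $\partial B_{-1}$ and $\partial B_0$. Each $A_i$ is connected, unbounded and disjoint from $\partial Q$, so it misses $Q$.

By local finiteness, there is a large $q$ with $B_q\cap Q=\emptyset$. The argument for (4.1) shows that $H_2$ meets $V_q$, necessarily at an interior point of $Q$. Near this point choose an open disc
$$D\subset \operatorname{int}Q\cap F^kA_{i_2}\cap F^{-k_q}B_q.$$
Now increase $k$ so that $k\ge k_q$. The inclusions $H_s\subset F^kA_{i_s}$ and $D\subset F^kA_{i_2}\cap F^{-k}B_q$ hold for the new $k$.

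Since $M\ne\Sigma$, there is an open disc $D'\subset\Sigma\setminus\pi(Q)$. Put $a=\min\{\mu(\pi D),\mu(D')\}$. Every $a$-net contains an arc from $\pi D$ to $D'$. An initial subarc lifts to an arc $\beta\subset Q$ from $D$ to $\partial Q$. There are two cases.

- If $\beta$ meets some $B_j$, then $j\ne q$. The arc $F^k\beta$ meets $B_j$ and $B_q$ and misses every $A_i$. Its projection is horizontal.
- Otherwise $\beta$ ends on $H_1$ or $H_3$. The arc $F^{-k}\beta$ meets two of the $A_i$ and misses every $B_j$. Its projection is vertical.

**Step 4. The projection.** For an $a$-net $N$, define
$$h(N)=\inf\{t\in\mathbb Z: f^tN\text{ contains a horizontal arc}\},$$
$$v(N)=\sup\{t\in\mathbb Z: f^tN\text{ contains a vertical arc}\}.$$
A graph cannot contain arbitrarily many disjoint arcs of diameter bounded below. So Step 2 gives $h(N)>-\infty$ and $v(N)<+\infty$. By Step 3, for every $t$ we have $h(N)\le t+k$ or $v(N)\ge t-k$. Hence both numbers are finite. Taking $t=h(N)-k-1$ gives
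$$h(N)\le v(N)+2k+1.\tag{4.2}$$

Suppose $N\cup N'$ is a graph with at most $m$ vertices. Let $r$ be given by Step 2 for $m+2$ arcs of either type. We claim that
$$v(N')<h(N)+2r.\tag{4.3}$$
Otherwise, for $t=h(N)+r$, the graph $f^t(N\cup N')$ contains $m+2$ disjoint horizontal arcs and $m+2$ disjoint vertical arcs. Two arcs of each type avoid all vertices. By Step 1, these four arcs lie in a single open edge. Both vertical arcs then contain the gap between the two horizontal arcs, which contradicts their disjointness.

By (4.2), (4.3) and symmetry in $N,N'$, we have $|h(N)-h(N')|\le 2r+2k$. Also $h(f^nN)=h(N)-n$. Lemma 3.2 applies. ∎

## 5. Invariant annuli in the absence of horseshoes

Fix a Brouwer model. If $p\in M$ has period $q$, the *loop of $p$* is the projection of a path from a lift $\tilde p$ to $F^q\tilde p$. It is well defined up to homotopy, and it is essential in $M$.

**Proposition 5.1.** *Suppose the model has no horseshoe. To each periodic point $p\in M$ whose loop is null-homologous in $\Sigma$, one can assign an $f$-invariant open annulus $U(p)\subset M$ containing $p$, so that:*

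1. *$U(p)$ is $\pi_1$-injective in $M$, and the loop of every periodic point $x\in U(p)$ is homotopic in $M$, rel $x$, to an essential loop in $U(p)$;*
2. *any two of these annuli are equal or disjoint.*

*Proof.* Write $F^q\tilde p=T\tilde p$, where $T$ is a nontrivial deck transformation. Concatenating transverse paths gives a properly embedded transverse line $\gamma:\mathbb R\to X$ through the orbit of $\tilde p$, with $\gamma(t+1)=T\gamma(t)$. Its projection is a loop $\ell$ that is null-homologous in $\Sigma$. Call the two sides of $\gamma$ *top* and *bottom*.

Let $\phi_t$ be the leaf through $\gamma(t)$. The *band* $\mathcal B=\bigcup_t\phi_t$ is open and connected. Define a continuous function $\theta:\mathcal B\to\mathbb R$ by $\theta=t$ on $\phi_t$. It increases strictly along transverse paths, and $\theta\circ T=\theta+1$.

Put $\hat M=X/\langle T\rangle$ and $\hat{\mathcal B}=\mathcal B/\langle T\rangle$, and let $\hat f$ be the map of $\hat M$ induced by $F$. We lift $\mu$ to invariant measures on $X$ and $\hat M$.

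**Step 1. No leaf meeting $\ell$ is closed, and $\hat{\mathcal B}$ has finite measure.**

All crossings of $\ell$ with leaves have the same sign. A closed leaf meeting $\ell$ would therefore have nonzero intersection number with $\ell$, which is impossible.

Fix $t_0$ and a flow box around $\ell(t_0)$. Choose a short transversal $\sigma$ in this box that is disjoint from $\ell$ and crosses the plaque of $\ell(t_0)$. For $t$ near $t_0$, the points $\ell(t)$ lie on distinct plaques meeting $\sigma$, and all lie on the same side of $\sigma$.

Suppose two of these plaques belong to one leaf. The leaf arc between their intersection points with $\sigma$ leaves $\sigma$ on one side and returns on the other. It thus passes through one of the two points $\ell(t)$. Closing this arc along $\sigma$ gives a loop with nonzero intersection number with $\ell$, again a contradiction.

By compactness, the circle is covered by some finite number $K$ of intervals, on each of which $\ell$ meets every leaf at most once. So $\hat{\mathcal B}\to M$ is at most $K$-to-one, and $\hat{\mathcal B}$ has measure at most $K$.

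**Step 2. The complement of the band.**

The band meets each transversal in an interval, because a leaf separating two leaves of $\mathcal B$ must meet $\gamma$. Hence $\partial\mathcal B$ is a union of leaves, and near each point of $\partial\mathcal B$ the band occupies exactly one side of the leaf. It follows that $X\setminus\mathcal B$ is a disjoint union of half-planes bounded by these leaves. We call them *complementary*. Each lies on the top or the bottom side.

Define the *position* of a complementary half-plane $H$ by
$$\theta(H)=\sup\{t:H\subset L(\phi_t)\}\in[-\infty,+\infty].$$
Then $\theta(TH)=\theta(H)+1$. If the backward orbit of $x\in\mathcal B$ leaves the band, it enters a complementary source $A$. If the forward orbit leaves, it enters a complementary sink $B$. In these respective cases,
$$\theta(A)\le\theta(x),\qquad \theta(x)\le\theta(B).\tag{5.1}$$

Cutting $X$ along $\gamma$ and finitely many leaves $\phi_t$ shows the cyclic order of half-planes with positions in $(-c,c)$. First comes $\overline{R(\phi_{-c})}$, then the top half-planes by increasing position, then $\overline{L(\phi_c)}$, then the bottom half-planes by decreasing position.

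*Claim. If a complementary source $A$ and a complementary sink $B$ lie on the same side, their positions are finite.*

Join $A$ to $\gamma$ by a path $\alpha$ consisting of a short transverse segment into $\mathcal B$, followed by a leaf segment. Join $\gamma$ to $B$ by a similar path $\beta$. For some $c$ we have $A\cup\alpha\subset R(\phi_c)$, so $\theta(A)<+\infty$.

Suppose $\theta(B)=+\infty$. For large $k$, the path $T^{-k}\beta$ starts on $\gamma$ before the endpoint of $\alpha$, and it ends in $L(\phi_c)$. Within the closed side in question, the connected unbounded set $A\cup\alpha$ separates these two endpoints. The path misses $A$, so it meets $\alpha$. This cannot hold for all large $k$, since the deck group acts properly. Thus $\theta(B)<+\infty$. The lower bounds follow by symmetry, which proves the claim.

**Step 3. If $A,B$ are complementary and $A\to B$, then their positions are finite and $\theta(B)-\theta(A)\le1$.**

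First suppose that $A$ and $B$ lie on the same side, so that their positions are finite. Assume $\theta(B)-\theta(A)>1$. For each $k\ge0$, the pairs $\{A,T^kB\}$ and $\{TA,T^{k+1}B\}$ are linked. Lemma 4.1 and induction give $A\to T^kB$ for all $k\ge0$. Choose an integer $e$ with
$$\theta(A)<\theta(B)+e<\theta(A)+2.$$
Then $T^2$, $A$ and $T^eB$ form a horseshoe, contrary to hypothesis.

It remains to exclude *crossings*, that is, relations $A\to B$ between opposite sides. We first show that a crossing in one direction forces a crossing in the other.

Let $\chi:\hat M\to[0,1]$ be a smooth function equal to $0$ below, and $1$ above, a compact collar of $\gamma/\langle T\rangle$ contained in $\hat{\mathcal B}$. Summing $d\chi$ over the sheets of $\hat M\to M$ gives a closed 1-form with compact support in $M$, Poincaré dual to $\pm\ell$. Its extension by zero to $\Sigma$ is therefore exact, say equal to $du$. Since $F$ commutes with the deck group, for $y\in M$ we have
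$$\sum_{\hat y\mapsto y}\bigl(\chi(\hat f\hat y)-\chi(\hat y)\bigr)=u(fy)-u(y).$$
The function $\chi\circ\hat f-\chi$ has compact support. Integrating gives
$$\int_{\hat M}(\chi\circ\hat f-\chi)\,d\mu=0.\tag{5.2}$$

Suppose there is no crossing from top to bottom. Let $Y\subset\hat M$ be the projection of the union of the forward orbits of all top half-planes. Then $\hat fY\subset Y$, and $Y$ misses the projections of the bottom half-planes. So $1_Y-\chi$ vanishes outside $\hat{\mathcal B}$, and it is integrable by Step 1. Thus (5.2) also holds with $1_Y$ in place of $\chi$. This says that $\hat f^{-1}Y\setminus Y$ is null.

A crossing from bottom to top would give a nonempty open subset of $\hat f^{-n}Y\setminus Y$ for some $n$. So there is none. The same argument applies with the sides exchanged.

Consequently, if there is any crossing, there are crossings $A^{\rm top}\to B^{\rm bot}$ and $A^{\rm bot}\to B^{\rm top}$. All four positions are finite by the claim. Translating the second pair, we may assume that
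$$\theta(B^{\rm top})>\theta(A^{\rm top})+1.$$
Choose $c$ so that all four positions lie in $(-c,c)$. The orbit of $\tilde p$ gives $\overline{R(\phi_{-c})}\to\overline{L(\phi_c)}$. This pair is linked with $\{A^{\rm top},B^{\rm bot}\}$, so Lemma 4.1 gives $A^{\rm top}\to\overline{L(\phi_c)}$. This new pair is linked with $\{A^{\rm bot},B^{\rm top}\}$, so $A^{\rm top}\to B^{\rm top}$. That contradicts the first paragraph of this step.

**Step 4. The points that stay in the band.**

For a complementary half-plane $H$, let $H^*=\bigcup_{n\in\mathbb Z}F^nH$. This set is open, connected, unbounded and $F$-invariant.

By Step 1 and Poincaré recurrence, almost every orbit that stays in $\mathcal B$ in one time direction stays there in both. Thus almost every point of $H^*\cap\mathcal B$ comes from a complementary source and goes to a complementary sink, one of which is $H$. By (5.1), Step 3 and continuity,
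$$\operatorname{diam}\theta(H^*\cap\mathcal B)\le1.\tag{5.3}$$

Put $O=\bigcup_HH^*$ and
$$W=X\setminus\overline O=\operatorname{int}\bigcap_{n\in\mathbb Z}F^n\mathcal B.$$
This set is invariant under $F$ and $T$, and $\overline W\subset\mathcal B$. By (5.3),
$$|\theta(F^ny)-\theta(y)|\le1\quad\text{if }y\in\overline O\text{ and }y,F^ny\in\mathcal B.\tag{5.4}$$
In particular, $\tilde p\in W$.

Almost every $x\in W$ projects to a point of $\hat{\mathcal B}$ that is recurrent in both time directions. For such a point,
$$\theta(F^nx)\to\pm\infty\quad\text{as }n\to\pm\infty.\tag{5.5}$$
Indeed, the sequence is strictly increasing. If it had a finite limit in either direction, recurrence would make every term congruent to that limit modulo $1$, which is absurd.

**Step 5. $W$ is connected and simply connected.**

Call a component $V$ of $W$ *long* if the interval $\theta(V)$ has length greater than $5$.

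Every component $V$ has a long iterate. This is clear if $V=X$. Otherwise, choose $y\in\partial V\subset\overline O\cap\overline W$, and choose $x\in V$ satisfying (5.5). By (5.4), $\theta(F^nx)-\theta(F^ny)\to+\infty$.

Next, suppose that $V,V'$ are distinct components whose $\theta$-images both contain $[c-2,c+2]$. Each contains an arc crossing the strip between $\phi_{c-2}$ and $\phi_{c+2}$. Together with segments of these two leaves, the arcs bound a compact rectangle $Q$. It lies in $\mathcal B$, since its boundary does and complementary half-planes are unbounded.

If some $H^*$ meets $Q$, then it meets $\partial Q$, necessarily on $\phi_{c-2}$ or $\phi_{c+2}$. By (5.3), it misses $Q\cap\{|\theta-c|<1\}$. Therefore
$$\operatorname{int}Q\cap\{|\theta-c|<1\}\subset W.$$
The leaf $\phi_c$ contains a segment in $Q$ joining the two arcs. This segment connects $V$ to $V'$ in $W$, a contradiction.

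Applied to $V$ and $TV$, this shows that a long component is $T$-invariant. Its $\theta$-image is then $\mathbb R$, so there is only one long component. It is the only $T$-invariant component, so it is $F$-invariant. Since every component has a long iterate, $W$ is connected.

Finally, a Jordan curve in $W$ encloses no point of any of the connected unbounded sets $H^*$. So the disc that it bounds lies in $W$.

**Step 6. Conclusion.**

If $x\in W$ satisfies (5.5), then $\mathcal B$ is exactly the union of the leaves that separate two points of the orbit of $x$. Thus almost every point of $W$ determines $\mathcal B$, and hence determines $W$.

Let $W'$ be constructed in the same way from a periodic point $p'$, and let $S$ be a deck transformation. It follows that $SW\cap W'\neq\emptyset$ implies $SW=W'$. In particular, the translates of $W$ are equal or disjoint, and the stabilizer of $W$ preserves $\mathcal B$.

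By Step 1, this stabilizer acts freely on the line of leaves $\{\phi_t\}$. It is abelian by Hölder's theorem. It is a subgroup of the free group $\pi_1(M)$ and contains $T$, so it is infinite cyclic.

Therefore $U(p)=\pi(W)$ is a $\pi_1$-injective invariant open annulus containing $p$, and (2) holds. The remaining part of (1) holds because $W$ is connected and $F$-invariant. ∎

## 6. Proof of Theorem A

By Proposition 4.2, the conclusion of Proposition 5.1 holds in every Brouwer model for a distortion element.

**Proposition 6.1.** *Let $f$ be a distortion element. Suppose $f$ preserves an open annulus $\mathbb A\subset\Sigma$ and each of its ends, and the core of $\mathbb A$ is null-homologous in $\Sigma$. Then all periodic points in $\mathbb A$ have the same rotation number.*

*Proof.* Suppose not. By (PB), there are periodic points with four distinct rotation numbers. Replace $f$ by a power, and fix a lift $\tilde f$ to the universal cover of $\mathbb A$. We may then assume that these are fixed points $p_1,\dots,p_4$ whose rotation numbers $k_1,\dots,k_4$ are integers differing pairwise by at least $3$. Put $J=\{k_i\pm1:1\le i\le 4\}$.

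Suppose we have essential invariant open annuli $U_i\subset\mathbb A$ with $p_i\in U_i$, any two of which are equal or disjoint. Initially take all $U_i=\mathbb A$. Given $j\in J$, we refine them as follows.

On each distinct annulus, choose an isotopy from the identity to $f$ whose lift ends at $\tau^{-j}\tilde f$, and apply (F). The trajectory of $p_i$ has degree $k_i-j\ne0$. So $p_i$ lies in one of the resulting Brouwer models. Its loop is null-homologous in $\Sigma$, and Proposition 5.1 gives an annulus $U(p_i)\subset U_i$.

By part (1) of that proposition, $U(p_i)$ is essential in $\mathbb A$, and the trajectory of every fixed point in it has nonzero degree. So it contains no fixed point of rotation number $j$. By part (2), the new annuli are still equal or disjoint. Replace $U_i$ by $U(p_i)$.

After doing this for every $j\in J$, no $U_i$ contains a fixed point with rotation number in $J$. By (PB), no $U_i$ contains two of the four chosen points. The annuli are therefore pairwise disjoint. Renumber them from bottom to top in $\mathbb A$.

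Let $U$ be the union of $U_2$, $U_3$ and the region between them. It is an invariant open annulus. Its core is null-homologous, so it separates $\Sigma$. Its complement contains $U_1$ on one side and $U_4$ on the other. Let $\rho_-$ and $\rho_+$ be the rotation numbers of $\tilde f$ on the lower and upper circles of prime ends of $U$.

The annulus $U_3$ is a neighborhood of the upper end of $U$. Add the upper circle of prime ends to $U_3$, and double along this circle. We obtain a homeomorphism of an open annulus that preserves a finite measure of full support. It has recurrent points with rotation numbers $k_3$ and $\rho_+$.

If $|\rho_+-k_3|>1$, then (PB) gives a fixed point with rotation number $k_3+1$ or $k_3-1$. It cannot lie on the circle, and it cannot lie in either copy of $U_3$. Hence $|\rho_+-k_3|\le1$. Similarly, $|\rho_--k_2|\le1$. So $\rho_+\ne\rho_-$, contradicting Proposition 3.3. ∎

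Now let $f$ be a distortion element of $\mathrm{Homeo}_0(\Sigma,\mu)$.

### The sphere

The map $f$ has a fixed point by the Lefschetz theorem, and a second one by Brouwer's translation theorem and Poincaré recurrence. Suppose it has a third periodic point. After passing to a power, it has three fixed points, and it is isotopic to the identity relative to them. Apply (F) with these points as $Z_0$.

By (P), there is a periodic point $p$ that is not fixed. A core of $U(p)$ is essential in $S^2\setminus Z$, so it separates two points $z,z'\in Z$. Consider the annulus $S^2\setminus\{z,z'\}$, with the lift given by the isotopy. By Proposition 5.1(1), $p$ has nonzero rotation number. A third point of $Z$ has rotation number zero. This contradicts Proposition 6.1.

### Positive genus

We first show that, after passing to a power, $f$ has a lift $\tilde f$ to $\tilde\Sigma$ that commutes with the deck group and satisfies
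$$\sup_x\operatorname{dist}(x,\tilde f^nx)=o(n).\tag{6.1}$$

In genus at least two, every element of $\mathrm{Homeo}_0(\Sigma,\mu)$ has a unique lift commuting with the deck group. Its maximal displacement is subadditive on the group, so distortion gives (6.1).

On the torus, the $\mu$-mean of $\tilde g-\mathrm{id}$ defines a homomorphism to $\mathbb R^2/\mathbb Z^2$. Abelian groups have no distortion elements, so a power of $f$ has a lift of mean displacement zero. The diameter of the range of $\tilde g-\mathrm{id}$ is subadditive and independent of the lift. It bounds the maximal displacement when the mean is zero. This gives (6.1) again.

Choose an isotopy whose lift ends at $\tilde f$, and apply (F). By (6.1), the rotation vector of $\mu$ is zero, and every periodic orbit is contractible in $\Sigma$. By (P), there is a periodic point $p$ that is not fixed. We have $Z\neq\emptyset$, because a transverse loop cannot be contractible in the foliated surface. Thus Proposition 5.1 applies to every periodic point outside $Z$.

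For each such point $x$, a nonzero power of the core of $U(x)$ is contractible in $\Sigma$. Since $\pi_1(\Sigma)$ is torsion-free, the core bounds a disc, which is unique. Let $\Delta(x)$ be the union of this disc with $U(x)$. It is an $f$-invariant open disc.

The core of $U(p)$ is essential in $\Sigma\setminus Z$, so it encloses a point $z\in Z$. Choose a lift of $\Delta(p)$, containing lifts $\tilde p$ and $\tilde z$. In the annulus $\tilde\Sigma\setminus\{\tilde z\}$, measure rotation numbers using the lifted isotopy. The periodic point $\tilde p$ has a rational rotation number $\rho\ne0$, while any other lift of $z$ has rotation number zero.

The lifted measure is finite near $\tilde z$. So (PB) gives a periodic point $\tilde p'$ with rotation number $\rho/2$. Its projection $p'$ is not in $Z$. By Proposition 5.1(1), the lift of $U(p')$ through $\tilde p'$ contains a loop that winds around $\tilde z$. Hence the lift of $\Delta(p')$ through $\tilde p'$ contains $\tilde z$.

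The annuli $U(p)$ and $U(p')$ are equal or disjoint, and both enclose $z$. So $\Delta(p)$ and $\Delta(p')$ are nested. Let $\Delta$ be the larger disc. Its lift through $\tilde z$ contains both $\tilde p$ and $\tilde p'$. The invariant annulus $\Delta\setminus\{z\}$ therefore contains periodic points with rotation numbers $\rho$ and $\rho/2$. This contradicts Proposition 6.1, and Theorem A is proved. ∎

## 7. Group actions

Any action on a compact connected surface induces an action with the same kernel on a closed connected orientable surface. To see this, double along the boundary if there is one, and take orientation-preserving lifts to the orientation cover if the surface is non-orientable. The induced invariant measure has no atoms and full support. So we may assume that $\Sigma$ is closed and orientable.

The homomorphic image of a distortion element either has finite order or is a distortion element. The mapping class group of $\Sigma$ has no distortion elements: see [FLM] in genus at least two, and note that it is virtually free or finite in the remaining cases.

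### Pseudo-rotations

Let $\mathbb A$ be the sphere minus two points. Consider lifts $\tilde g$ of $\mu$-preserving homeomorphisms of $\mathbb A$ that preserve orientation and each end. Write $\rho(\tilde g)=\rho$ if $d(\tilde g^n,\cdot)/n$ converges in measure to the constant $\rho$.

**Lemma 7.1.** *If $u$ has no periodic point in $\mathbb A$, then $\rho(\tilde u)$ exists and is irrational. Where defined, $\rho$ is invariant under conjugation by such lifts, changes sign under inversion, and is additive on commuting lifts.*

*Proof.* By (R) and (PB), all positively recurrent points of $u$ have the same irrational rotation number $\rho$. These points have full measure. For a compact set $K\subset\mathbb A$ and $\varepsilon>0$, it follows that
$$\mu\{x:u^nx\in K,\ |d(\tilde u^n,x)/n-\rho|>\varepsilon\}\longrightarrow0.$$
The set where $u^nx\notin K$ has measure $\mu(\mathbb A\setminus K)$, which can be made arbitrarily small. This proves convergence in measure.

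The other assertions follow from the invariance of $\mu$ and the identity
$$d(\tilde g\tilde h,x)=d(\tilde g,hx)+d(\tilde h,x).$$
For conjugation, expand $d(\tilde g\tilde u^n\tilde g^{-1},x)$ into three terms. The two outer terms have distributions independent of $n$, so they tend to zero in measure after division by $n$. For additivity, use $(\tilde u\tilde v)^n=\tilde u^n\tilde v^n$. For inversion, use $d(\tilde u^{-n},x)=-d(\tilde u^n,u^{-n}x)$. ∎

### Lattices

For a lattice $\Gamma$ as in Theorem B we use three results:

- modulo the center, $\Gamma$ is arithmetic [Mar];
- every normal subgroup of $\Gamma$ is finite or has finite index [Mar];
- the word metric on $\Gamma$ is Lipschitz equivalent to the metric induced from the Lie group [LMR]. In particular, nontrivial unipotent elements are distortion elements.

Combining distortion with the normal subgroup theorem follows [Po, FH06].

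**Lemma 7.2.** *The lattice $\Gamma$ contains a free abelian subgroup $V$, all of whose nontrivial elements are distortion elements of $\Gamma$, and an element $g$ that normalizes $V$ and acts on it with infinite order.*

*Proof.* First suppose the Lie group has trivial center. After passing to a subgroup of finite index, $\Gamma$ is a torsion-free arithmetic subgroup of an adjoint, $\mathbb Q$-simple, $\mathbb Q$-isotropic group. Let $\mathbf U$ be the unipotent radical of a minimal $\mathbb Q$-parabolic subgroup. The nilpotent group $\Gamma\cap\mathbf U$ is Zariski dense in $\mathbf U$.

If $\mathbf U$ is nonabelian, choose $g,u\in\Gamma\cap\mathbf U$ whose commutator is nontrivial and central in this subgroup. Take $V=\langle u,[g,u]\rangle$.

If $\mathbf U$ is abelian, the $\mathbb Q$-rank is one. A Levi subgroup is then the almost direct product of a one-dimensional split torus and a $\mathbb Q$-anisotropic reductive group $\mathbf M$. The real rank is at least two, so $\mathbf M(\mathbb R)$ is noncompact. Its cocompact lattice $\Gamma\cap\mathbf M(\mathbb R)$ therefore contains an element $g\ne1$. The Levi subgroup acts faithfully on $\mathbf U$, so $V=\Gamma\cap\mathbf U$ works.

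In general, apply this construction modulo the finite center. The preimage of $V$ is a finite central extension of a finitely generated abelian group, so its center has finite index. For suitable $k$, the $k$-th powers of its central elements form a characteristic free abelian subgroup of finite index. Use this subgroup and a lift of $g$. ∎

*Proof of Theorem B.* The homomorphism from $\Gamma$ to the mapping class group kills a nonzero power of a distortion element. Its kernel is infinite, and hence has finite index. Replacing $\Gamma$ by this kernel, we have a homomorphism $\Gamma\to\mathrm{Homeo}_0(\Sigma,\mu)$.

Suppose its image is infinite. Then its kernel is finite, so the subgroup $V$ of Lemma 7.2 acts faithfully. By Theorem A, $\Sigma=S^2$, and each nontrivial element of $V$ has exactly two periodic points, both fixed. Since $V$ is abelian, this pair is the same for all of them. The element $g$ preserves the pair, so $g^2$ fixes both points. Let $\mathbb A$ be their complement.

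Choose $u\in V$ with $v=g^2ug^{-2}\ne u$. Choose a lift $\tilde u$, and let $\tilde v$ be its conjugate by a lift of $g^2$. Lemma 7.1 gives $\rho(\tilde v)=\rho(\tilde u)$.

Since $u$ and $v$ commute, $\tilde v\tilde u\tilde v^{-1}=\tau^k\tilde u$ for some integer $k$. Conjugation invariance forces $k=0$. So the lifts commute, and
$$\rho(\tilde v\tilde u^{-1})=0.$$
But $vu^{-1}$ is a nontrivial element of $V$, so this number is irrational by Lemma 7.1. This contradiction proves the theorem. ∎

*Proof of Corollary C.* (1) Doubling the disc gives homeomorphisms of the sphere that fix a circle pointwise. Theorem A therefore excludes distortion elements, both for the disc and in positive genus. A finitely generated nilpotent group that is not virtually abelian contains a distortion element.

(2) Higman's group is
$$\langle a_i\ (i\in\mathbb Z/4)\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2\rangle.$$
Its generators are distortion elements, and any quotient in which they all have finite order is trivial [Hi]. So its image in the mapping class group is trivial, and it acts through $\mathrm{Homeo}_0(\Sigma,\mu)$.

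Suppose some $a_{i+1}$ acts with infinite order. By Theorem A, $\Sigma=S^2$ and this element has exactly two periodic points. The element $a_i^2$ fixes both, and it conjugates $a_{i+1}$ to $a_{i+1}^4$. Lemma 7.1 gives $4\rho\equiv\rho\pmod 1$ for an irrational number $\rho$, which is impossible. Thus all generators act with finite order, and the action is trivial. ∎
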